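\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,bm,cite,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\bx}{\bar{\mathsf{x}}}
\newcommand{\by}{\bar{\mathsf{y}}}
\newcommand{\va}{\underline{\mathsf{a}}}
\newcommand{\vx}{\underline{\mathsf{x}}}
\newcommand{\vn}{\circledast}
\newcommand{\cn}{\boxtimes}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\Bh}{\mathfrak{B}}
\newcommand{\E}{\mathrm{E}}

\begin{document}

\title{Universal Capacity Optimality of Spatially Coupled LDPC Codes
on Channels with Memory and Multiple Users}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Regular spatially coupled low-density parity-check (LDPC) codes achieve capacity on all binary memoryless symmetric channels under belief propagation (BP). Numerical studies dating from 2011 suggest that they also reach the information limits of intersymbol-interference and multiple-access channels. Proofs have been confined to erasure models and other special cases. We prove this universality conjecture for all stationary ergodic channels, with any number of users and any modulation. Joint BP decoding reaches the whole uniform-input rate region to within an arbitrary gap $\delta$ per coded bit. The degrees, coupling width and chain length are explicit and polynomial in $1/\delta$. They depend only on $\delta$ and the rates, and not on the channel, its memory or the number of users. The same ensembles attain the Slepian--Wolf region of every ergodic source. We also prove threshold saturation for fixed degrees. The main tool is a one-sided area property which needs no smoothness of the detector.
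\end{abstract}

\section{Introduction}

\subsection{Coded Systems with Memory and Multiple Users}
Suppose that $K$ users share a channel, and that user $k$ sends $b_k$ coded bits $X^k_\tau\in\{0,1\}^{b_k}$ in time slot $\tau$. A typical received signal is
\begin{equation}\label{eq:isi}
Y_\tau=\sum_{k=1}^K\sum_{s=0}^{\nu}\bm G_{k,s}\,\mu_k(X^k_{\tau-s})+N_\tau ,
\end{equation}
where $\mu_k$ is a modulation map, $\bm G_{k,s}$ is a gain matrix, and the noise $N_\tau$ is independent and identically distributed (IID). This includes intersymbol-interference (ISI) channels, the Gaussian multiple-access channel (MAC), multi-antenna channels and bit-interleaved coded modulation.

We use a wider model. Write $X_\tau=(X_\tau^1,\dots,X_\tau^K)$. Throughout the paper,
\begin{equation}\label{eq:model}
(X_\tau,Y_\tau)_{\tau\in\mathbb Z}\ \text{ is stationary and ergodic,}
\end{equation}
and $Y_\tau$ takes values in a standard Borel space. We speak of a \emph{channel} when the input bits are IID and uniform. Other input laws describe distributed source coding with side information $Y$. The receiver knows the law of the process.

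The standard receiver alternates between an \emph{a posteriori} probability (APP) detector and the BP decoders of the users. A code tuned to one detector generally loses rate with another. For binary memoryless symmetric (BMS) channels, where there is no detector, Kudekar, Richardson and Urbanke \cite{KRU13} proved that one spatially coupled regular ensemble serves all channels of a given capacity. Density evolution (DE) computations indicate the same behavior on ISI channels \cite{KK11a,NYPN12,MGL21} and MACs \cite{KK11b,YNPN11}. They lead to the following conjecture.

\emph{Universality conjecture:} Under joint BP decoding, regular spatially coupled LDPC ensembles achieve the uniform-input information rate of ISI channels and the uniform-input rate region of MACs, with no adaptation of the code to the channel.

The recent survey \cite{Qiu26} still reports the Gaussian MAC case as an empirical finding.

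\subsection{Contributions of this Paper}
We start from the principle that Liu, Liang, Ma and Ping \cite{Liu21} applied to approximate message passing. The area under the transfer curve of a detector measures the mutual information. Hence a code whose own curve matches that of the detector loses no rate. Such matching normally calls for a new code for each channel.

We use the principle to rule out decoding failure. If a coupled decoder stalls, its spatial profile traces a path along which the two transfer curves almost coincide. The two areas must then almost agree. This is impossible when the rates are strictly inside the rate region. The argument gives the following results.
\begin{itemize}
\item We establish an area inequality for the coupled chain at every iteration (Proposition~\ref{pro:area}). For a stalled chain its error is at most $d/w$ per bit, where $d$ is the variable degree and $w$ is the coupling width. The error does not depend on the detector.
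\item We prove the universality conjecture for the entire model \eqref{eq:model} (Theorem~\ref{the:main} and Corollary~\ref{cor:design}). The code parameters and the number of iterations are explicit. A final bit-flipping pass makes the block error probability arbitrarily small.
\item For fixed degrees, we prove that coupled BP succeeds whenever the potential of the uncoupled system is positive (Theorem~\ref{the:sat}).
\item We show that almost every sampled code works simultaneously on all channels of bounded memory that satisfy the rate conditions (Corollary~\ref{cor:single}).
\end{itemize}

\subsection{Connection to Existing Works}
Coupled LDPC codes originate in \cite{FZ99}. Threshold saturation was proved for the erasure channel in \cite{KRU11} and for BMS channels in \cite{KRU13,KYMP14}. The potential-function proofs in \cite{YJNP12,YJNP14} cover finite-dimensional recursions, including erasure versions of ISI channels and MACs. Gaussian noise leads instead to a recursion on densities. Among recent results, \cite{LyuHe} treats nonbinary coupled codes, \cite{Kasai26a} treats MacKay--Neal codes on BMS channels, and \cite{Kasai26b} reduces symmetric Markov noise to the BMS case. We know of no earlier proof of the conjecture for general ISI channels with Gaussian noise or for the Gaussian MAC. For a single BMS channel, the capacity statement of Theorem~\ref{the:main} is due to \cite{KRU13}.

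Several ingredients are borrowed. Area theorems go back to \cite{AKB04,BN07,MMRU09}, and our swap of one observation at a time is a finite-difference form of the argument in \cite{MMRU09}. Comparison with a monotone one-sided chain, and summation of a potential along it, appear in \cite{KRU13,KYMP14,YJNP14,KRU15}. The moment expansion of entropy is from \cite{Mon05}. Random cosets and windowed detection follow \cite{KMM03}. The final flipping pass is that of \cite{SS96}, and its use for coupled codes is noted in \cite{KRU13}.

The proofs in \cite{KYMP14,YJNP14} control a second derivative of the potential. With a detector present, that derivative depends on the channel. The new step here is to replace it by an inequality that follows from data processing alone. This is why one ensemble can serve all ergodic channels.

\subsection{Notations}
Entropy and rates are in bits. For $S\subseteq\{1,\dots,K\}$ we write $X^S$ for the bits of the users in $S$, and $b(S)=\sum_{k\in S}b_k$. We put $b=\sum_kb_k$. The subscript $1{:}W$ selects slots $1,\dots,W$. Sans-serif letters are densities of log-likelihood ratios (LLRs), and underlined ones are $K$-tuples of densities. The user index is omitted when one user is fixed.

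\subsection{Paper Outline}
Section II collects the needed facts and defines the codes and the receiver. Section III gives the area properties and the two theorems. Section IV turns them into a code design and applies it. The longer proofs are in the appendices.

\section{Preliminaries}

\subsection{Symmetric Densities}
Let $\mathcal X$ be the set of probability laws $\sx$ on $[-\infty,\infty]$ with $\sx(-dl)=e^{-l}\sx(dl)$. Each describes a BMS channel: on input $\xi\in\{0,1\}$ the output is $(-1)^\xi l$ with $l\sim\sx$, and this output is its own LLR. The point masses $\Delta_\infty$ and $\Delta_0$ are the perfect and the useless channel.

With $D=\tanh(l/2)$, the operation $\vn$ adds independent LLRs and $\cn$ multiplies independent values of $D$. Define
\[
\Ent(\sx)=\E\log_2(1+e^{-l}),\qquad
\Bh(\sx)=\E e^{-l/2}=\E\sqrt{1-D^2},\qquad
u_n(\sx)=1-\E D^{2n},
\]
and $\gamma_n=[2n(2n-1)\ln2]^{-1}$, so that $\sum_{n\ge1}\gamma_n=1$. We extend $\Ent$ linearly to differences of densities. We write $\sx\preceq\sx'$ if the channel $\sx'$ is degraded with respect to $\sx$. Tuples are compared componentwise. The next lemma lists standard facts from \cite[Ch.~4]{RU08}, \cite[Sec.~II]{KYMP14} and \cite[Sec.~II]{KRU13}.

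\begin{lemma}[Density Calculus]\label{lem:basic}\leavevmode
\begin{enumerate}[(a)]
\item $\Ent(\sx)=\sum_n\gamma_nu_n(\sx)$, $\ 1-u_n(\sx\cn\sy)=(1-u_n(\sx))(1-u_n(\sy))$, and $\Ent(\sx\vn\sy)+\Ent(\sx\cn\sy)=\Ent(\sx)+\Ent(\sy)$.
\item $\sx\preceq\sx'$ if and only if $\E_{\sx}\varphi(|D|)\le\E_{\sx'}\varphi(|D|)$ for every concave nonincreasing $\varphi$. The order is preserved by mixtures, $\vn$ and $\cn$. The functionals $u_n,\Ent,\Bh$ are nondecreasing in it.
\item $u_1\le u_n$, $\ u_1\le\Bh\le\sqrt{u_1}$ and $\Ent\le\Bh$. Also, $\Bh(\sx\vn\sy)=\Bh(\sx)\Bh(\sy)$ and $\Bh(\sx\cn\sy)\le\Bh(\sx)+\Bh(\sy)$.
\item $\mathcal X$ is compact in the metric $d_{\Ent}(\sx,\sx')=\sum_n\gamma_n|u_n(\sx)-u_n(\sx')|$. Both operations are continuous, monotone sequences converge, and the order passes to limits.
\end{enumerate}
\end{lemma}

Combining the three identities in (a) gives
\begin{equation}\label{eq:bilinear}
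\Ent(\sx\vn\sy)=\sum_n\gamma_n\,u_n(\sx)\,u_n(\sy).
\end{equation}
In particular,
\begin{equation}\label{eq:super}
\sx\preceq\sx',\ \ \sy\preceq\sy'\quad\Longrightarrow\quad
0\le\Ent\big(\sx\vn(\sy'-\sy)\big)\le\Ent\big(\sx'\vn(\sy'-\sy)\big).
\end{equation}

These densities also describe asymmetric observations. Let $\xi$ be a bit with any prior, and let $O$ be any observation. The \emph{density of $\xi$ given $O$} is the law $\sg$ of
\[
(-1)^\xi\ln\frac{\Pr(\xi=0\mid O)}{\Pr(\xi=1\mid O)} .
\]
By Bayes' rule, $\sg\in\mathcal X$ and $H(\xi\mid O)=\Ent(\sg)$. If $Z$ is the output of a BMS channel $\sa$ with input $\xi$ and independent noise, then
\begin{equation}\label{eq:combine}
H(\xi\mid O,Z)=\Ent(\sg\vn\sa).
\end{equation}
If $\xi-O-O'$ is a Markov chain, the density given $O'$ is degraded with respect to $\sg$. This follows from Lemma~\ref{lem:basic}(b) and Jensen's inequality, because $\varphi(|\cdot|)$ is concave on $[-1,1]$.

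\subsection{Rate Region}
For a set $S$ of users, let
\begin{equation}\label{eq:h}
h_W(S)=\tfrac1W H\big(X^S_{1:W}\mid X^{S^c}_{1:W},Y_{1:W}\big),\qquad
h(S)=\lim_{W\to\infty}h_W(S)=\inf_Wh_W(S).
\end{equation}
The limit exists by subadditivity. For a channel,
\[
I(S)=b(S)-h(S)=\lim_{W\to\infty}\tfrac1WI\big(X^S_{1:W};Y_{1:W}\mid X^{S^c}_{1:W}\big).
\]
Let $R_k$ be the rate of user $k$ per coded bit. The \emph{uniform-input rate region} is
\begin{equation}\label{eq:region}
\sum_{k\in S}b_kR_k\le I(S)\qquad\text{for all }S.
\end{equation}
For $K=1$, $I(\{1\})$ is the symmetric information rate.

The numbers $h(S)$ are the limits for any decoder. Suppose that $X_{1:n}$ can be recovered with vanishing error probability from $Y_{1:n}$ and $m_k$ parity bits of each user $k$. Fano's inequality then gives
\begin{equation}\label{eq:converse}
\sum_{k\in S}m_k\ge n\,h(S)-o(n).
\end{equation}
These are the Slepian--Wolf conditions for ergodic sources \cite{Cover75}.

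\begin{lemma}[Finite-State Processes]\label{lem:fs}
Let $(\sigma_\tau)$ be a stationary Markov chain on a finite set $\Sigma$. Suppose that, given this chain, the pairs $(X_\tau,Y_\tau)$ are independent, with laws determined by $(\sigma_{\tau-1},\sigma_\tau)$. Then $h_W(S)\le h(S)+2W^{-1}\log_2|\Sigma|$.
\end{lemma}
\begin{IEEEproof}
Put $\eta=H(X^S_{1:W}\mid X^{S^c}_{1:W},Y_{1:W},\sigma_0,\sigma_W)$. Then $Wh_W(S)\le\eta+2\log_2|\Sigma|$. Given $\sigma_0,\sigma_W,\dots,\sigma_{qW}$, the $q$ consecutive blocks are independent, and each depends only on its two end states. Hence $qWh_{qW}(S)\ge q\eta$. Let $q\to\infty$.
\end{IEEEproof}

\subsection{Overview of Coupled Codes and Joint BP}\label{sec:bp}
\emph{Ensemble:} User $k$ independently draws a code from the regular $(d_k,r_k,L,w)$ ensemble \cite{KRU13,KYMP14}, which we construct as follows. Let $M$ be a multiple of $w\prod_kr_k$.
\begin{itemize}
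\item Each position $i=1,\dots,L$ has $b_kM$ variable nodes of degree $d_k$. Each position $j=1,\dots,L+w-1$ has $b_kMd_k/r_k$ checks of degree $r_k$.
\item At each position, the variable sockets are put in uniformly random order and cut into $w$ equal groups, numbered $0,\dots,w-1$. The same is done independently for the check sockets.
\item Group $s$ at variable position $i$ is joined, in order, to group $s$ at check position $i+s$. The remaining check sockets are attached to known zeros.
\end{itemize}
The code has rate at least
\begin{equation}\label{eq:rate}
1-\frac{d_k}{r_k}\Big(1+\frac{w-1}{L}\Big).
\end{equation}
The bits at position $i$ occupy slots $(i-1)M+1,\dots,iM$. Thus the positions are sent one after another.

The decoder is given $Y_{1:LM}$ and the syndromes of $X^1_{1:LM},\dots,X^K_{1:LM}$. This is directly the source coding problem. On a channel, each user adds a uniform scrambling word, known to the receiver, to its codeword. The transmitted bits are then IID uniform, and their syndrome is that of the scrambling word. So the two problems coincide. All error probabilities include the average over scrambling words.

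\emph{Joint BP:} Fix an integer $W\ge1$. The \emph{window} of a bit in slot $\tau$ consists of slots $\tau-W,\dots,\tau+W$, truncated at the ends of the frame. Variable-to-check LLRs start at $0$. Each iteration has three steps.
\begin{enumerate}
\item Each check applies the usual $\tanh$ rule, with the sign set by its syndrome bit. Let $\ell_v$ be the sum of all check messages into bit $v$.
\item For each bit $v$, the detector takes the conditional law $\pi$ of the window's bits given the window's outputs. It returns the extrinsic LLR
\begin{equation}\label{eq:det}
e_v=\ln\frac{\sum_{\xi:\,\xi_v=0}\pi(\xi)\prod_{v'\ne v}p_{v'}(\xi_{v'})}
{\sum_{\xi:\,\xi_v=1}\pi(\xi)\prod_{v'\ne v}p_{v'}(\xi_{v'})},
\qquad p_{v'}(0)=1-p_{v'}(1)=\frac1{1+e^{-\ell_{v'}}}.
\end{equation}
\item Bit $v$ sends to each check the sum of $e_v$ and its other $d_k-1$ check messages. Its decision is the sign of $e_v+\ell_v$. Ties count as errors.
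\end{enumerate}
For a finite-state channel, \eqref{eq:det} is the windowed BCJR detector of \cite{KMM03}.

\emph{Density evolution:} Given $\va=(\sa^1,\dots,\sa^K)$, observe each bit $v$ of user $k$ through an independent BMS channel $\sa^k$, with output $Z_v$. For a bit $v$ in slot $0$, let $\sg_v(\va)$ be its density given $Y_{-W:W}$ and the $Z_{v'}$ of all other bits in its window. The \emph{transfer function} $\Gamma^k(\va)$ is the average of $\sg_v(\va)$ over the $b_k$ bits of user $k$ in slot $0$. Degrading $\va$ degrades these observations, so $\Gamma^k$ is monotone.

The DE recursion for user $k$ is
\begin{subequations}\label{eq:DE}
\begin{align}
\bx_j^{k,t}&=\frac1w\sum_{s=0}^{w-1}\sx_{j-s}^{k,t},&
\sy_j^{k,t}&=(\bx_j^{k,t})^{\cn(r_k-1)},\\
\by_i^{k,t}&=\frac1w\sum_{s=0}^{w-1}\sy_{i+s}^{k,t},&
\sa_i^{k,t}&=(\by_i^{k,t})^{\vn d_k},\\
\sx_i^{k,t+1}&=\Gamma^k(\va_i^t)\vn(\by_i^{k,t})^{\vn(d_k-1)},&&1\le i\le L.
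\end{align}
\end{subequations}
Initially $\sx_i^{k,0}=\Delta_0$ for $1\le i\le L$. Outside this range, $\sx_i^{k,t}=\Delta_\infty$ for all $t$.

\begin{lemma}[Validity of DE]\label{lem:DE}
Assume \eqref{eq:model}. The ensemble-average bit error probability of user $k$ at position $i$, after iteration $t+1$, has limit superior at most $\Bh(\sa_i^{k,t})$ as $M\to\infty$.
\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{app:DE}.
\end{IEEEproof}

\section{Capacity Optimality of Coupled LDPC Codes}

\subsection{Area Property of the Detector}
Define the residual entropy
\begin{equation}\label{eq:Phi}
\Phi_W(\va)=\tfrac1WH\big(X_{1:W}\mid Y_{1:W},Z_{1:W}\big),
\end{equation}
where $Z$ is generated by $\va$ as above. It rises from $0$ to $h_W(\{1,\dots,K\})$ as the side information goes from perfect to useless. The next lemma bounds the area under the transfer function, along any monotone path, by the increase of $\Phi_W$.

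\begin{lemma}[Detector Area]\label{lem:det}\leavevmode
\begin{enumerate}[(a)]
\item If $\va\preceq\va'$, then
$\Phi_W(\va')-\Phi_W(\va)\ge\sum_kb_k\,\Ent\big(\Gamma^k(\va)\vn(\sa'^k-\sa^k)\big)$.
\item For every $S$,
$\ \Phi_W(\va)\le h_W(S)+\sum_{k\notin S}b_k\Ent(\sa^k)$.
\item For all $\va,\va'$,
$\ |\Phi_W(\va')-\Phi_W(\va)|\le\sum_kb_k\,d_{\Ent}(\sa^k,\sa'^k)$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
Change the side channels of the $bW$ bits in slots $1,\dots,W$ from $\va$ to $\va'$, one bit at a time. Consider the step for a bit $v$ of user $k$. Let $O$ consist of $Y_{1:W}$ and the current side observations of the other bits of the block. Let $\sg$ be the density of $X_v$ given $O$. The chain rule gives
\[
H(X_{1:W}\mid O,Z_v)=H(X_v\mid O,Z_v)+H(X_{1:W}\mid X_v,O).
\]
The last term does not involve $Z_v$. By \eqref{eq:combine}, the step therefore changes $W\Phi_W$ by $\Ent(\sg\vn(\sa'^k-\sa^k))$. Together with \eqref{eq:bilinear}, this proves (c).

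Now let $\va\preceq\va'$. The block lies inside the window of $v$, and every current side channel is degraded with respect to its counterpart in $\va$. Hence $O$ can be simulated from the observations that define $\sg_v(\va)$, shifted to the slot of $v$. So $\sg_v(\va)\preceq\sg$. Apply \eqref{eq:super} and sum over $v$ to obtain (a).

For (b), first reveal the bits of the users outside $S$. Each such bit of user $k$ costs at most $H(X_v\mid Z_v)\le\Ent(\sa^k)$, by \eqref{eq:combine} and \eqref{eq:bilinear}. The remaining entropy is at most $Wh_W(S)$.
\end{IEEEproof}

\subsection{Area Property of the Coupled Chain}
The \emph{one-sided chain} is \eqref{eq:DE} with $L=\infty$. All the update maps are monotone. Induction on $t$ therefore gives
\begin{equation}\label{eq:mono}
\sx_i^{k,t+1}\preceq\sx_i^{k,t}\preceq\sx_{i+1}^{k,t}
\end{equation}
in this chain. The same relations hold for $\bx,\sy,\by$ and $\sa$. Induction also shows that the densities of the one-sided chain are degraded with respect to those of any finite chain.

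The transfer curve of a check of user $k$ is $f_k(u)=1-(1-u)^{r_k-1}$. Its normalized area function is
\begin{equation}\label{eq:F}
F_k(u)=r_k\int_0^uz\,f_k'(z)\,dz=1-(1-u)^{r_k-1}\big(1+(r_k-1)u\big),
\end{equation}
which increases from $0$ to $1$. Define the \emph{code area}
\begin{equation}\label{eq:A}
A_k(\sx)=\frac{d_k}{r_k}\sum_n\gamma_nF_k\big(u_n(\sx)\big).
\end{equation}
Its full value $A_k(\Delta_0)=d_k/r_k$ is the redundancy of the uncoupled code.

\begin{proposition}[Coupled Area Inequality]\label{pro:area}
In the one-sided chain, for every $t\ge0$, $N\ge1$ and set $S$ of users,
\begin{equation}\label{eq:area}
\Phi_W(\va_N^t)\ge\sum_{k\in S}b_k\Big[A_k(\bx_N^{k,t})-\frac{d_k}{w}\big(1+E_N^{k,t}\big)\Big],
\end{equation}
where $E_N^{k,t}=\sum_{i=1}^{N-1}\big[\Ent(\sx_i^{k,t})-\Ent(\sx_i^{k,t+1})\big]\ge0$.
\end{proposition}
\begin{IEEEproof}
See Appendix~\ref{app:area}.
\end{IEEEproof}

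The quantity $E_N^{k,t}$ is the progress made in one iteration. Thus the decoder must keep moving as long as the code area exceeds the detector area by more than $d_k/w$ per bit.

\subsection{Capacity Optimality}

\begin{theorem}[Universal Capacity Optimality]\label{the:main}
Let $0<\delta\le1/4$ and $\Lambda=\ln(e/\delta)$. Choose integers
\begin{equation}\label{eq:par}
d\ge100\Lambda^2/\delta,\qquad r_k\ge d,\qquad w\ge d/\delta,\qquad L\ge1,
\end{equation}
and let user $k$ use the $(d,r_k,L,w)$ ensemble. Let the process \eqref{eq:model} satisfy
\begin{equation}\label{eq:cond}
h(S)\le\sum_{k\in S}b_k\Big(\frac d{r_k}-4\delta\Big)\qquad\text{for all nonempty }S.
\end{equation}
Take any $W$ such that $h_W(S)\le h(S)+\delta$ for all $S$. Put
\begin{equation}\label{eq:T}
p=\Big\lceil\log_2\log_2\frac{4b}\delta\Big\rceil,\quad
N_0=L+w+(K+1)pw,\quad
J=\Big\lceil\frac{2bdN_0}{w\delta}\Big\rceil,\quad
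T_0=(K+1)(p+J).
\end{equation}
Then the following hold for every $m\ge1$, after $T_0+m$ iterations of joint BP.
\begin{enumerate}[(i)]
\item The bit error probability of each user has limit superior at most $2^{-2^m}$ as $M\to\infty$.
\item After a further bit-flipping pass, the probability that any bit of any user is wrong has limit superior at most $C\,2^{-2^m}$. The constant $C$ depends only on $d,L,r_1,\dots,r_K$.
\end{enumerate}
\end{theorem}
\begin{IEEEproof}
See Appendix~\ref{app:main} for (i) and Appendix~\ref{app:flip} for (ii).
\end{IEEEproof}

We make three comments on Theorem~\ref{the:main}.
\begin{itemize}
\item Condition \eqref{eq:cond} meets the converse \eqref{eq:converse} up to $4\delta$ per bit and the termination loss in \eqref{eq:rate}.
\item Only the receiver depends on the process. Every sufficiently large $W$ is admissible, by \eqref{eq:h}. Neither \eqref{eq:par} nor $T_0$ depends on $W$, and no mixing rate is assumed.
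\item No decoding order is prescribed among the users. The inequality \eqref{eq:area} is applied to whichever set $S$ happens to be undecoded.
\end{itemize}

\subsection{Fixed Degrees}
Proposition~\ref{pro:area} also applies to small degrees. The limit $\Phi=\lim_W\Phi_W$ exists by subadditivity. For $\vx\in\mathcal X^K$, define the \emph{potential}
\begin{equation}\label{eq:U}
U(\vx)=\sum_kb_kA_k(\sx^k)-\Phi\big(\va(\vx)\big),\qquad
\sa^k(\vx)=\big((\sx^k)^{\cn(r_k-1)}\big)^{\vn d_k}.
\end{equation}
For one BMS channel, this is the potential functional of \cite{KYMP14}.

\begin{theorem}[Threshold Saturation]\label{the:sat}
Assume \eqref{eq:model} and fix degrees $d_k,r_k\ge3$. Suppose that $U(\vx)>0$ for every $\vx\ne(\Delta_\infty,\dots,\Delta_\infty)$. Then there are $w_0$ and $W_0$ with the following property. For all $w\ge w_0$, $W\ge W_0$ and $L$, the bit error probability of joint BP tends to zero as $M\to\infty$ and then $t\to\infty$.
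\end{theorem}
\begin{IEEEproof}
See Appendix~\ref{app:sat}.
\end{IEEEproof}

\subsection{Comparisons with Alternative Schemes}
\emph{1) Curve matching:} The designs in \cite{BN07,Liu21} shape the code to one transfer curve. Theorem~\ref{the:main} uses only the areas $h(S)$, so the shape of the curve is irrelevant.

\emph{2) Successive decoding:} Multilevel codes with multistage decoding approach the information rate of ISI channels \cite{SPS07}, and rate splitting reaches the MAC region \cite{RU96}. In both schemes the transmitter sets the layers according to the channel. Here each user has a single code.

\emph{3) Universal polarization:} The construction in \cite{ST18} is universal over classes of hidden Markov processes with a forgetting property. Theorem~\ref{the:main} needs only ergodicity, and its code parameters do not grow with the memory.

\section{Code Design and Applications}

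\subsection{Choice of Parameters}

\begin{corollary}[Universality Conjecture]\label{cor:design}
Let $0<\delta\le1/6$ and $0\le R_k\le1-6\delta$. Set
\[
d=\Big\lceil\frac{100\ln^2(e/\delta)}{\delta}\Big\rceil,\qquad
r_k=\Big\lceil\frac d{1-R_k-\delta}\Big\rceil,\qquad
w=\lceil d/\delta\rceil,\qquad L=\lceil w/\delta\rceil .
\]
The code of user $k$ has rate at least $R_k$. For all sufficiently large $W$, conclusions (i) and (ii) of Theorem~\ref{the:main} hold on every stationary ergodic channel with
\begin{equation}\label{eq:gap}
\sum_{k\in S}b_k(R_k+6\delta)\le I(S)\qquad\text{for all }S.
\end{equation}
For fixed $K$ and $b$, $T_0=O(\delta^{-3}\ln^2(1/\delta))$.
\end{corollary}
\begin{IEEEproof}
We have $r_k>d$ and $d/(r_k-1)-d/r_k\le1/d\le\delta$. Hence
\[
1-R_k-2\delta\le d/r_k\le1-R_k-\delta .
\]
The upper bound and \eqref{eq:rate} give the rate. The lower bound and \eqref{eq:gap} give \eqref{eq:cond}. The order of $T_0$ follows from \eqref{eq:T}.
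\end{IEEEproof}

A process is \emph{$\nu$-dependent} if its values in slots $\tau\le0$ are independent of its values in slots $\tau>\nu$. For such processes, universality holds for individual codes.

\begin{corollary}[One Code for All Channels]\label{cor:single}
Fix the parameters in Theorem~\ref{the:main}, including $b_k$, $W$ and $m$. Fix also $\nu$ and $\eta>0$. Consider the class of all $\nu$-dependent processes that satisfy the hypotheses of that theorem. With probability tending to one as $M\to\infty$, the sampled codes have bit error probability at most $2^{-2^m}+\eta$ simultaneously for every process in the class.
\end{corollary}
\begin{IEEEproof}
See Appendix~\ref{app:single}.
\end{IEEEproof}

\subsection{Examples}
\begin{itemize}
\item \emph{ISI channels and coded modulation:} The model \eqref{eq:isi} is $\nu$-dependent. It satisfies Lemma~\ref{lem:fs} with $|\Sigma|=2^{\nu b}$. So any $W\ge\max\{1,2\nu b/\delta\}$ works for all gains, noise laws and labelings. Both corollaries apply.
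\item \emph{Gaussian MAC:} Take $\nu=0$ and $K=2$ in \eqref{eq:isi}. One pair of codes works for all gains whose uniform-input pentagon contains the rate pair with margin $6\delta$ per coded bit. Neither time sharing nor rate splitting is used.
\item \emph{Nonuniform inputs:} Consider an interior point of the capacity region of a discrete memoryless MAC. Choose a time-sharing variable $Q$ and conditionally independent inputs for which all rate constraints are strict. By continuity we may take the input probabilities to be dyadic. Let user $k$ map $b_k$ bits and a shared IID sequence $Q_\tau$ to its input symbol, and append $Q_\tau$ to the output. For small $\delta$, \eqref{eq:gap} holds. Thus the full capacity region is achieved, with only the mappers depending on the channel.
\item \emph{Distributed source coding:} For $L\ge w/\delta$, user $k$ sends at most $d/r_k+\delta$ syndrome bits per source bit. Theorem~\ref{the:main} therefore approaches every point of the Slepian--Wolf region of an ergodic source, for syndrome rates up to one bit per source bit.
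\end{itemize}

\section{Conclusion}
We proved that regular spatially coupled LDPC ensembles reach the uniform-input rate region of every stationary ergodic multiuser channel under joint BP. The proof compares the area of the detector with the area of the code along the spatial profile of the decoder. Its error term is independent of the channel.

The constants in \eqref{eq:par} have not been optimized. For a general process, the cost of evaluating \eqref{eq:det} may be exponential in $bW$, although it does not grow with the block length. For fixed degrees, we have not addressed whether the boundary of the region $U>0$ is also the threshold of optimal decoding of the uncoupled ensemble.

\appendices

\section{Proof of Proposition~\ref{pro:area}}\label{app:area}
Fix $t$. We omit it from the notation and write $\sx_i^+$ for $\sx_i^{t+1}$.

\emph{Step 1: the detector side.} Let $i\ge1$ and fix a user. Put $\sy=\by_i$ and $\sy'=\by_{i+1}$, so that $\sy\preceq\sy'$. We have
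\[
\sa_{i+1}-\sa_i=\sum_{s=0}^{d_k-1}\sy'^{\,\vn s}\vn\sy^{\vn(d_k-1-s)}\vn(\sy'-\sy).
\]
In each term, replace the $s$ factors $\sy'$ by $\sy$. By \eqref{eq:super} and \eqref{eq:DE},
\[
\Ent\big(\Gamma^k(\va_i)\vn(\sa_{i+1}-\sa_i)\big)\ge d_k\,\Ent\big(\sx_i^+\vn(\by_{i+1}-\by_i)\big).
\]
Apply Lemma~\ref{lem:det}(a) to $\va_i\preceq\va_{i+1}$ and sum over $i$. Since $\Phi_W(\va_1)\ge0$,
\begin{equation}\label{eq:step1}
\Phi_W(\va_N)\ge\sum_kb_kd_kQ_k,\qquad
Q_k=\sum_{i=1}^{N-1}\Ent\big(\sx_i^{k,+}\vn(\by^k_{i+1}-\by^k_i)\big).
\end{equation}
Every $Q_k$ is nonnegative, so the users outside $S$ may be dropped.

\emph{Step 2: the code side.} Fix a user $k$ and a moment index $n$. Write
\[
z_i=u_n(\sx_i),\quad z_i^+=u_n(\sx_i^+),\quad\bar z_j=u_n(\bx_j),\quad
q_j=u_n(\sy_j)=f_k(\bar z_j),\quad\bar q_i=u_n(\by_i).
\]
These sequences lie in $[0,1]$ and are nondecreasing in the position. Also $z_i^+\le z_i$, and $z_i=\bar z_i=0$ for $i\le0$. The averaging in \eqref{eq:DE} gives
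\begin{equation}\label{eq:steps}
0\le\bar q_{i+1}-\bar q_i=\frac{q_{i+w}-q_i}w\le\frac1w,\qquad
0\le\bar z_{j+1}-\bar z_j=\frac{z_{j+1}-z_{j+1-w}}w\le\frac1w .
\end{equation}
By \eqref{eq:bilinear}, the coefficient of $\gamma_n$ in $Q_k$ is
\begin{equation}\label{eq:c1}
\sum_{i=1}^{N-1}z_i^+(\bar q_{i+1}-\bar q_i)
\ge\sum_{i\le N-1}z_i(\bar q_{i+1}-\bar q_i)-\frac1w\sum_{i=1}^{N-1}(z_i-z_i^+).
\end{equation}
We now move the average from $q$ to $z$:
\begin{equation}\label{eq:c2}
\sum_{i\le N-1}z_i(\bar q_{i+1}-\bar q_i)
=\frac1w\sum_{s=0}^{w-1}\ \sum_{j\le N-1+s}z_{j-s}(q_{j+1}-q_j)
\ge\sum_{j=0}^{N-1}\bar z_j(q_{j+1}-q_j).
\end{equation}
The inequality discards the nonnegative terms with $j\ge N$. By \eqref{eq:steps}, $\bar z_j\ge z-1/w$ for all $z\in[\bar z_j,\bar z_{j+1}]$. Therefore
\begin{equation}\label{eq:c3}
\sum_{j=0}^{N-1}\bar z_j(q_{j+1}-q_j)
\ge\int_0^{\bar z_N}\Big(z-\frac1w\Big)f_k'(z)\,dz
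\ge\frac{F_k(\bar z_N)}{r_k}-\frac1w .
\end{equation}
Combine \eqref{eq:c1}--\eqref{eq:c3}, multiply by $d_k\gamma_n$, and sum over $n$. This gives
\[
d_kQ_k\ge A_k(\bx_N^k)-\frac{d_k}w\big(1+E_N^{k,t}\big).
\]
Substitution in \eqref{eq:step1} proves \eqref{eq:area}.

\section{Proof of Theorem~\ref{the:main}(i)}\label{app:main}

\subsection{A Dichotomy for Each User}
Condition \eqref{eq:cond} with $S=\{k\}$ implies $r_k\le d/\delta$. Put
\[
\kappa=\frac\delta{2\Lambda},\qquad\theta_k=1-\kappa^{1/(r_k-1)},
\]
so that $f_k(\theta_k)=1-\kappa$. Since $\ln(2\Lambda)\le\Lambda$, we have
\[
(r_k-1)\theta_k\le\ln(1/\kappa)\le2\Lambda-1 .
\]
Hence $\theta_k\le1/2$, and \eqref{eq:F} gives $1-F_k(\theta_k)\le2\Lambda\kappa=\delta$. As $u_n\ge u_1$ and $d/r_k\le1$, it follows that
\begin{equation}\label{eq:large}
u_1(\sx)>\theta_k\quad\Longrightarrow\quad A_k(\sx)\ge d/r_k-\delta .
\end{equation}

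Below $\theta_k$, the code makes progress without help from the detector. We claim that
\begin{equation}\label{eq:psi}
f_k(u)^{(d-1)/2}\le u^2\qquad\text{for }0\le u\le\theta_k .
\end{equation}
At $d=100\Lambda^2/\delta$ we have $\ln(d/\delta)\le5\Lambda$ and $\delta(d-1)\ge99\Lambda^2$. The ratio $(d-1)/\ln(d/\delta)$ increases with $d$. So every $d$ in \eqref{eq:par} satisfies
\[
\kappa(d-1)\ge8\ln(d/\delta)\ge8\ln r_k .
\]
If $u\le r_k^{-2}$, then $f_k(u)\le r_ku\le\sqrt u$, and \eqref{eq:psi} follows from $d\ge9$. If $r_k^{-2}<u\le\theta_k$, then
\[
f_k(u)^{(d-1)/2}\le e^{-\kappa(d-1)/2}\le r_k^{-4}\le u^2 .
\]
This proves the claim.

Suppose now that $u_1(\bx_j^{k,t})\le u\le\theta_k$ for $j=i,\dots,i+w-1$. Then $\Bh(\by_i^{k,t})\le f_k(u)^{1/2}$. Lemma~\ref{lem:basic}(c) and \eqref{eq:psi} give
\begin{equation}\label{eq:small}
u_1(\sx_i^{k,t+1})\le u^2,\qquad
\Ent(\sa_i^{k,t})\le\Bh(\sa_i^{k,t})\le u^2 .
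\end{equation}
This holds in the finite chain as well as in the one-sided chain.

\subsection{No Set of Users Can Stall}
Work in the one-sided chain. Call user $k$ \emph{active} at $(t,j)$ if $u_1(\bx_j^{k,t})>\theta_k$. By \eqref{eq:mono}, a user active at $(t,j)$ is also active at earlier times and at larger positions.

Suppose that $k$ is not active at $(t,j)$. Induction with \eqref{eq:small} gives $u_1(\bx_{j'}^{k,t+m})\le\theta_k^{2^m}$ for all $m\ge0$ and $j'\le j-mw$. Taking $m=p-1$, and using \eqref{eq:small} and \eqref{eq:mono} once more, we get
\begin{equation}\label{eq:tiny}
\Ent(\sa_i^{k,t'})\le2^{-2^p}\le\frac\delta{4b}
\qquad\text{for } i\le j-pw,\ \ t'\ge t+p .
\end{equation}

For $s=0,\dots,K+1$, put $t_s=s(p+J)$ and $N_s=N_0-spw$. Let $S_s$ be the set of users active at $(t_s,N_s)$. Then $S_0\supseteq S_1\supseteq\dots\supseteq S_{K+1}$. These $K+1$ inclusions cannot all be strict. Choose $s\le K$ with $S_s=S_{s+1}=:S$, and put $N=N_{s+1}$.

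Assume that $S$ is nonempty. Consider the $J$ times $t_s+p\le t<t_{s+1}$. At each of them, the users in $S$ are active at position $N$. The other users satisfy \eqref{eq:tiny} at $i=N$. The sum of $\sum_kb_kE_N^{k,t}$ over these times telescopes and is at most $bN_0$. Hence one such $t$ satisfies
\[
\frac dw\sum_kb_kE_N^{k,t}\le\frac{dbN_0}{wJ}\le\frac\delta2 .
\]
For this $t$, Proposition~\ref{pro:area}, \eqref{eq:large} and $d/w\le\delta$ give
\begin{equation}\label{eq:lower}
\Phi_W(\va_N^t)\ge\sum_{k\in S}b_k\frac d{r_k}-2\delta\,b(S)-\frac\delta2 .
\end{equation}
On the other hand, Lemma~\ref{lem:det}(b), \eqref{eq:tiny}, \eqref{eq:cond} and the choice of $W$ give
\begin{equation}\label{eq:upper}
\Phi_W(\va_N^t)\le h(S)+\delta+\frac\delta4
\le\sum_{k\in S}b_k\frac d{r_k}-4\delta\,b(S)+\frac{5\delta}4 .
\end{equation}
Together, \eqref{eq:lower} and \eqref{eq:upper} imply $b(S)\le7/8$. This is impossible for nonempty $S$. Therefore $S$ is empty, and so is $S_{K+1}$. That is, no user is active at $(T_0,L+w)$.

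\subsection{Completion}
By comparison with the one-sided chain, the finite chain satisfies $u_1(\bx_j^{k,T_0})\le\theta_k$ for every user and every check position. We can now apply \eqref{eq:small} at all of its positions simultaneously. Induction gives
\[
\Bh(\sa_i^{k,T_0+m-1})\le\theta_k^{2^m}\le2^{-2^m},\qquad1\le i\le L .
\]
Lemma~\ref{lem:DE} completes the proof.

\section{Proof of Theorem~\ref{the:sat}}\label{app:sat}
By Lemma~\ref{lem:det}(c), the functions $\Phi_W$ are equicontinuous on the compact space $\mathcal X^K$. Hence $\Phi_W\to\Phi$ uniformly, and $U$ is continuous. The set
\[
\Omega=\{\vx:\ (r_k-1)^4u_1(\sx^k)\ge1/4\ \text{ for some }k\}
\]
is compact and excludes the perfect tuple. So $\epsilon=\min_\Omega U$ is positive. Choose $W_0$ and $w_0$ such that $\sup|\Phi_W-\Phi|\le\epsilon/3$ for $W\ge W_0$, and $\sum_kb_kd_k/w_0\le\epsilon/3$.

In the one-sided chain, $\vx_i^t$ converges monotonically to some $\vx_i^\infty$ as $t\to\infty$. In turn, $\vx_i^\infty$ converges monotonically to some $\vx^*$ as $i\to\infty$. Apply \eqref{eq:area} with $S$ the set of all users. Let $t\to\infty$, which sends $E_N^{k,t}$ to zero, and then let $N\to\infty$. By Lemma~\ref{lem:basic}(d) and Lemma~\ref{lem:det}(c),
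\[
\Phi_W\big(\va(\vx^*)\big)\ge\sum_kb_kA_k(\sx^{*k})-\sum_kb_kd_k/w .
\]
Thus $U(\vx^*)\le2\epsilon/3$, so $\vx^*\notin\Omega$.

Since $\vx_i^\infty\preceq\vx^*$, there is a finite time at which $(r_k-1)^4u_1(\sx_i^{k,t})<1/4$ for all $k$ and all $i\le L$. The same holds in the finite chain. There, put
\[
\beta_t=(r_k-1)^2\max_i\Bh(\sx_i^{k,t}).
\]
At the time just found, $\beta_t<1/2$. Lemma~\ref{lem:basic}(c) gives $\Bh(\by_i^{k,t})\le\beta_t/(r_k-1)$. As $d_k\ge3$, it follows that $\beta_{t+1}\le\beta_t^2$ from that time on. Hence $\Bh(\sa_i^{k,t})\to0$, and Lemma~\ref{lem:DE} applies.

\section{From Density Evolution to Codes}

\subsection{Proof of Lemma~\ref{lem:DE}}\label{app:DE}
\emph{The computation graph.} Choose a root uniformly among the bits of user $k$ at position $i$. Trace its decision back through the $t+1$ iterations. Call a bit \emph{entered} if it is the root or is reached from a check. The output of an entered bit uses two sets of checks:
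\begin{itemize}
\item its own checks, except the one from which it was reached;
\item all checks of the other bits in its window.
\end{itemize}
Each such check uses the messages of the previous iteration on its remaining sockets. The number of sockets explored is bounded independently of $M$.

Reveal the random orderings only at the sockets that are needed. Up to total variation $O(1/M)$, each edge then has an independent uniform offset $s$. Each entered bit has an independent uniform slot within its position, and an independent uniform index among its user's bits in that slot.

Fix any integer $\nu\ge0$. With probability $1-O(1/M)$, the checks reached are distinct, and the windows of the entered bits lie within their positions and are more than $\nu$ slots apart. We then call the root \emph{good}. The computation graph of a good root is a tree. Its \emph{type} records the offsets and the bit indices. There are finitely many types, and their limiting law does not depend on the process.

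\emph{The marks.} Mark each window by the pair $(\xi,\pi)$, where $\xi$ lists its true bits and $\pi$ is their conditional law given its outputs. The marks lie in a compact metric space and form a stationary ergodic sequence. By the ergodic theorem, their empirical law over the slots of any one position converges weakly, in probability, to the stationary law. The graph is independent of the process, and the slots are sampled independently. Hence the marks on the tree converge jointly in distribution to independent stationary marks.

Call $(-1)^{X_v}$ times an LLR for bit $v$ the \emph{signed} LLR. For each type, the signed decision LLR at the root is a function of the marks. Suppose that $\pi(\xi)>0$ in every window, as is true almost surely. By induction, every message then gives positive probability to the true value of its bit. So all normalizing constants are positive, and the function is continuous at that point as a map into $[-\infty,\infty]$. By the continuous mapping theorem, the signed decision LLR converges in distribution to its value on the tree with independent marks.

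\emph{The limiting law.} On that tree, a signed check output is obtained from the signed check inputs by the $\tanh$ rule, because the syndrome bit is the true parity. It therefore depends only on the subtree below that check.

Assume inductively that the signed variable-to-check messages have the densities in \eqref{eq:DE}. Then the signed sums $\ell_{v'}$ in a window are independent of each other and of the window's mark, and their densities are given by $\va$. So each $\ell_{v'}$ is exactly the output of the corresponding BMS side channel. Consequently \eqref{eq:det} is a true posterior LLR. Its signed density, averaged over the bit index, is $\Gamma^k(\va)$. It is independent of the signed messages from the bit's own checks. This proves the induction step.

The signed decision LLR thus has limiting density $\Gamma^k(\va_i^t)\vn\sa_i^{k,t}$. An error means that it lies in the closed set $[-\infty,0]$. The limit superior of the error probability is therefore at most the limiting mass of that set. This mass is at most
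\[
\Bh\big(\Gamma^k(\va_i^t)\vn\sa_i^{k,t}\big)\le\Bh(\sa_i^{k,t}).
\]

\subsection{Proof of Theorem~\ref{the:main}(ii)}\label{app:flip}
Fix a user, and put $n=b_kM$ and $r=r_k$.

\emph{Expansion.} Take a set of $s\le n/(2r)$ bits and expose its $ds$ edges one at a time. Given its offset, each edge ends at a uniform unexposed socket of one check position. There are at least $nd/2$ such sockets. So the edge meets an earlier check with probability at most $2rs/n$.

If the set has at most $3ds/4$ neighboring checks, then at least $ds/4$ such repeats occur. By the union bound, the probability that this happens for some set of size at most $\alpha n$ is at most
\[
\sum_{1\le s\le\alpha n}\Big(\frac{eLn}s\Big)^s2^{ds}\Big(\frac{2rs}n\Big)^{ds/4}
=\sum_{1\le s\le\alpha n}\big[C_0(s/n)^{d/4-1}\big]^s,
\qquad C_0=eL2^d(2r)^{d/4}.
\]
Choose $0<\alpha\le1/(2r)$ with $C_0\alpha^{d/4-1}\le1/2$. Each term is then at most $2^{-s}$ and tends to zero as $n\to\infty$. So the sum tends to zero.

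\emph{Flipping.} As in \cite{SS96}, repeatedly flip any bit whose flip lowers the number of unsatisfied checks. Assume that the expansion above holds.

An error set of size $1\le s\le\alpha n$ has more than $3ds/4$ neighbors. Hence more than $ds/2$ checks receive exactly one of its edges, and these checks are unsatisfied. Some erroneous bit has more than $d/2$ of them, so a flip is available.

Suppose that we start with at most $\lfloor\alpha n\rfloor/2$ errors. The number of unsatisfied checks then never exceeds $d\lfloor\alpha n\rfloor/2$. The error set changes by one bit per step, so it can never reach size $\lfloor\alpha n\rfloor$. The procedure therefore ends with no errors.

By part (i) and Markov's inequality, the starting condition fails with probability at most $(2L/\alpha)2^{-2^m}+o(1)$. Summing over the users proves (ii).

\subsection{Proof of Corollary~\ref{cor:single}}\label{app:single}
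Use the good roots and the types of Appendix~\ref{app:DE}, with the given $\nu$ and $T_0+m$ iterations. For a $\nu$-dependent process, the windows of a good root are exactly independent. Its error probability is therefore a number in $[0,1]$ determined by its type and the process. By Appendices~\ref{app:main} and~\ref{app:DE}, the average of this number under the limiting law of types is at most $2^{-2^m}$.

The explorations from two independent roots are asymptotically independent. By Chebyshev's inequality, the empirical law of types converges in probability to the limiting law. The fraction of roots that are not good also tends to zero in probability. Both quantities depend only on the graphs. Once their total variation error and this fraction sum to at most $\eta$, the claimed bound holds for every process in the class.

\end{document}
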